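# An almost logarithmic lower bound for the unimodular zeros of reciprocal Littlewood polynomials

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

A *Littlewood polynomial* has all its coefficients in $\{\pm1\}$. A polynomial $P$ of degree $n$ is *reciprocal* if $P(z)=z^nP(1/z)$. Borwein, Erdélyi and Littmann [BEL] asked for the least number $Z_{\mathcal L}(n)$ of distinct zeros of modulus one of a reciprocal Littlewood polynomial of degree $n$.

Drungilas [D] proved $Z_{\mathcal L}(n)\ge5$ for odd $n\ge 7$ and $Z_{\mathcal L}(n)\ge4$ for even $n\ge14$. Bedert [B1] proved that $Z_{\mathcal L}(n)\to\infty$, together with the analogous statement for cosine polynomials with coefficients $\pm1$. His proof uses compactness and gives no rate. We prove the following.

**Theorem 1.** *There is an absolute constant $c>0$ such that, for all large $n$,*
$$Z_{\mathcal L}(n)\ge c\,\frac{\log n}{\log\log n}.$$
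*Also, every $F(t)=\sum_{k=0}^n\pm\cos kt$ has at least $c\log n/\log\log n$ sign changes in a period.*

A related problem of Littlewood asks for the least number of zeros of a sum of $N$ distinct cosines. Erdélyi [E1, E2] and Sahasrabudhe [S] proved that this number tends to infinity, with triple-logarithmic bounds. The best previous lower bound is $c\log\log N/\log\log\log N$, due to Bedert [B2]. For signed coefficients, these quantitative bounds hold with $|F(0)|$ in place of $N$, so they give no bound for $Z_{\mathcal L}$. The best known upper bound is $O((N\log N)^{2/3})$; see [BEFL, JS]. A separate argument improves the lower bound exponentially.

**Theorem 2.** *If $A$ is a set of $N$ non-negative integers and $N$ is large, then $\sum_{n\in A}\cos nt$ has at least $c(\log N)^{2/7}(\log\log N)^{-4/7}$ sign changes in a period.*

**Method.** As in [B1], we compare the central coefficients of $P$ with its outermost ones, using an inequality of Fejér–Riesz type and Parseval's identity. The principle that few zeros force periodic coefficients comes from [BEL, E1, S], but we do not use the structure theorems of those papers.

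Instead, the Schur–Cohn matrix provides one scale at which the coefficients are nearly periodic (§3). This already settles even degrees and cosine polynomials. For odd degrees, we show that the proportion of exceptions decays on passing to smaller scales (§4), until none remain (§5). Theorem 2 is proved in §6.

## 2. Set-up and two tools

Let $H=\mathbb Z+\frac12$; the variable $\nu$ always ranges over $H$. We consider
$$f(t)=\sum_{|\nu|<N}a(\nu)e^{i\nu t},\qquad a(-\nu)=a(\nu),$$
where $a(\nu)=0$ for $|\nu|>N$, and $f$ is of one of two kinds:

* **(L)** $a(\nu)=\pm1$ for all $|\nu|<N$.
* **(P)** $a(2k-\frac12)=a(2k+\frac12)$ for all $k$, $a(\nu)=\pm1$ for $1<|\nu|<N$, and $a(\frac12)\in\{\pm1,\pm2\}$.

Let $Z\subset\mathbb R$ be the set of sign changes of $f$, and let $d=|Z\cap[0,2\pi)|$. The set $Z$ is symmetric and $2\pi$-periodic. Since $f(t+2\pi)=-f(t)$, the number $d$ is odd.

**Theorem 3.** *There is $c_0>0$ with the following property. If $N$ is large and $d\le c_0\log N/\log\log N$, then $f$ is not of kind (P), and $f$ has $\gg\sqrt{N/\log N}$ distinct zeros in $[0,2\pi)$.*

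This implies Theorem 1. If $P$ has odd degree $n$, take $f(t)=e^{-int/2}P(e^{it})$, which is of kind (L). If $n$ is even, take $f(t)=2\cos(t/2)e^{-int}P(e^{2it})$. For a cosine polynomial, take $f(t)=4\cos(t/2)F(2t)$. The last two are of kind (P), and these substitutions turn $k$ sign changes into at most $2k+1$.

**Conventions for §§2–5.** Put $\ell=\log N$. The symbols $\ll$ and $O$ hide absolute constants. We write $U\lesssim V$ for the one-sided bound $U\le\ell^CV$ with $C$ absolute, and $U=\tilde O(V)$ for $|U|\lesssim V$. Errors $O(N^{-100})$ are called *negligible* and are usually omitted.

Put $\Lambda=\ell^{C_0}$. The exponents $C$ below do not depend on $C_0$, and we take $C_0$ at least $100$ times as large as all of them. We then choose $c_0$ so small that
$$d\le \ell,\qquad \Lambda^{100d}\le N^{1/1000}.\tag{1}$$

Let $\psi_L(\nu)=e^{-\nu^2/L^2}$. Then $\psi_L(\nu)=\int_{\mathbb R}K_L(t)e^{i\nu t}dt$, where $K_L(t)=\frac{L}{2\sqrt\pi}e^{-L^2t^2/4}$. For a bounded sequence $h$, put
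$$h_L(t)=\sum_{\nu>0}h(\nu)\psi_L(\nu)e^{i\nu t}.$$
Finally, let $b(\nu)=a(N-\nu)$ for $0<\nu<N$, and $b(\nu)=0$ for $\nu>N$.

**Lemma 4.** *Let $1\le L\le\sqrt N$ and $\operatorname{dist}(t,Z)\ge\ell/L$. Let $\sigma$ be the sign of $f$ near $t$. Then, up to a negligible error,*
$$\sigma\operatorname{Re}a_L(t)\ge|b_L(t)|.$$

*Proof.* Let $\phi\in\mathbb R$ and $s_k=(\phi+2\pi k)/N$. Poisson summation gives
$$\frac{2\pi}N\sum_{k\in\mathbb Z}f(s_k)K_L(s_k-t)=\sum_{j\in\mathbb Z}e^{ij\phi}\sum_\nu a(\nu)\psi_L(\nu-jN)e^{i(\nu-jN)t}.$$
Up to a negligible error, the right side is $2\operatorname{Re}a_L(t)+2\operatorname{Re}(e^{-i\phi}b_L(t))$. On the left, the non-zero terms with $|s_k-t|<\ell/L$ have sign $\sigma$, and the remaining terms have negligible sum. Now optimise $\phi$. ∎

Define
$$Q(z)=\sum_{k=0}^{N-1}a(k+\tfrac12)z^k,\qquad Q^*(z)=z^{N-1}Q(1/z)=\sum_{k=0}^{N-1}b(k+\tfrac12)z^k.$$
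Then $f(t)=2\operatorname{Re}(e^{it/2}Q(e^{it}))$. Let $T_G$ denote multiplication by $G$ on the Hardy space of the disc. The *Schur–Cohn operator* is $\Delta=T_QT_Q^*-T_{Q^*}T_{Q^*}^*$. Its matrix in the basis $1,z,z^2,\dots$ is symmetric, with
$$\Delta_{j,j+m}=\sum_{0<\nu<j+1}\big(a(\nu)a(\nu+m)-b(\nu)b(\nu+m)\big)\qquad(j,m\ge0).\tag{2}$$

**Lemma 5.** *$Q$ has at most $d$ zeros in the open unit disc. Moreover $\Delta=\Delta_+-\Delta_-$, where $\Delta_\pm\ge0$ and $\operatorname{rank}\Delta_-\le d$.*

*Proof.* Let $t_1,\dots,t_d$ be the sign changes in a period. Choose the sign of
$$u(t)=\pm\prod_j2\sin\frac{t-t_j}2=e^{-idt/2}U(e^{it})$$
so that $uf\ge0$; here $U$ is a polynomial. Then $z^{-(d-1)/2}UQ$ has non-negative real part on the circle. For $s>0$, the argument principle shows that $UQ+sz^{(d-1)/2}$ has exactly $(d-1)/2$ zeros in the disc. Letting $s\to0$ proves the first claim.

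Since $|Q|=|Q^*|$ on the circle, we can write $Q=BG$ and $Q^*=B'G$. Here $G$ is a polynomial, $B$ and $B'$ are finite Blaschke products, and $\deg B\le d$. Take
$$\Delta_-=T_G(I-T_BT_B^*)T_G^*,\qquad\Delta_+=T_G(I-T_{B'}T_{B'}^*)T_G^*.$$
The middle factors are orthogonal projections, the first of rank $\deg B$. ∎

## 3. Approximate periodicity at one scale

By Dirichlet's theorem, there is a positive integer $q\le(\ell^2+1)^d$ with
$$|e^{iqt}-1|\ll\ell^{-2}\qquad(t\in Z).\tag{3}$$
By (1), $\Lambda q^2\le N^{1/1000}$. Define
$$\Gamma=\{2\pi j/q:0\le j<q\},\qquad\Xi=\{\xi\in\Gamma:\operatorname{dist}(\xi,Z)<\pi/q\},$$
$$\mathcal U=\{\operatorname{dist}(t,\tfrac{2\pi}q\mathbb Z):t\in Z\}.$$
Both $\Xi$ and $\mathcal U$ have at most $d$ elements, and $\Xi$ is symmetric modulo $2\pi$.

Put $R_i=\sqrt N\Lambda^{-i}$ and $\rho=\Lambda^{-20}$. Call an index $i\ge0$ *regular* if $\mathcal U\cap[1/R_i,\Lambda^2/R_i]=\emptyset$. At most $3d$ indices are irregular.

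**Lemma 6.** *There is $i_0$ with $R_{i_0}\ge N^{1/3}$ such that:*

1. *$|\Delta_{jk}|\le\rho R_{i_0}$ for all $j,k\le\Lambda R_{i_0}$;*
2. *for every $k\ge1$, at least $9k/10$ of the indices $i_0,\dots,i_0+k-1$ are regular.*

*Proof.* Consider $0\le i\le80d$. By (1), all these $R_i$ exceed $N^{1/3}$. The indices failing the second condition can be covered greedily by disjoint intervals, in each of which more than a tenth of the indices are irregular. So at most $30d$ indices fail it.

Suppose more than $50d$ indices fail the first condition. Then $d+1$ of them are congruent modulo $50$. By (2), $|\Delta_{jk}|\ll1+\min(j,k)$, and $\Delta_{jj}\in\{0,3\}$ for $j<N/2$. So for each of these $d+1$ indices $i$ there is a vector $v_i=R_i^{-1/2}(z^j\pm z^k)$, with $j,k\le\Lambda R_i$, such that $\langle\Delta v_i,v_i\rangle\le-\rho$. For $i\neq i'$ we have
$$|\langle\Delta v_i,v_{i'}\rangle|\ll\Lambda^{1-|i-i'|/2}.$$
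The off-diagonal row sums are therefore $O(\Lambda^{-24})$, and the matrix $(\langle\Delta v_i,v_{i'}\rangle)$ is negative definite. This contradicts Lemma 5. ∎

For $q$-periodic sequences $\varepsilon,\varepsilon':H\to\{\pm1\}$, write
$$\varepsilon(\nu)=\sum_{\xi\in\Gamma}\alpha_\xi e^{-i\nu\xi},\qquad\varepsilon'(\nu)=\sum_{\xi\in\Gamma}\alpha'_\xi e^{-i\nu\xi},\qquad\eta=\sum_{\xi\notin\Xi}(|\alpha_\xi|+|\alpha'_\xi|).$$
Thus $\sum|\alpha_\xi|^2=\sum|\alpha'_\xi|^2=1$. On $0<\nu<N$, let $x$ and $y$ be the indicators of $a(\nu)\ne\varepsilon(\nu)$ and $b(\nu)\ne\varepsilon'(\nu)$ respectively, and let them vanish elsewhere. Put
$$\mathcal E(R)=\sum_{0<\nu<R}(x(\nu)+y(\nu)).$$

**Proposition 7.** *The function $f$ is not of kind (P). Moreover, there are $\varepsilon,\varepsilon'$ as above, with $\varepsilon$ odd, such that $\mathcal E(R_{i_0})\le\Lambda^{-10}R_{i_0}$ and $\eta\le\Lambda^{-4}$.*

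*Proof.* Write $R=R_{i_0}$, and $\hat h(t)=\sum_{\nu\in H}h(\nu)e^{i\nu t}$.

*Step 1: spectral concentration.* By (2), Lemma 6 and partial summation, every Fourier coefficient of $W=|a_R|^2-|b_R|^2$ is $O(\rho R)$.

Let $r=\ell/R$. Let $\varphi$ be the convolution of the indicator of $\{\operatorname{dist}(t,Z)\le2r\}$ with the uniform probability measure on $[-r,r]$. Then $\varphi$ is even, $0\le\varphi\le1$, and $\varphi=1$ within distance $r$ of $Z$. It is supported in $S=\{\operatorname{dist}(t,Z)\le3r\}$. By Cauchy–Schwarz, the absolute values of its Fourier coefficients have sum $O(\sqrt d)$. Lemma 4 gives
$$\int_0^{2\pi}(1-\varphi)(\operatorname{Im}a_R)^2\le\int_0^{2\pi}(1-\varphi)W\lesssim\rho R.$$

Let $\gamma(\nu)=\operatorname{sgn}(\nu)a(\nu)\psi_R(\nu)$, so that $\hat\gamma=2i\operatorname{Im}a_R$. Define $\gamma^\flat$ by $\widehat{\gamma^\flat}=\varphi\hat\gamma$. Then $\gamma^\flat$ is real and odd, and
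$$\|\gamma-\gamma^\flat\|_2^2\lesssim\rho R,\qquad\|\gamma^\flat\|_2^2\ll R.\tag{4}$$

*Step 2: a uniform estimate.* If $\hat h$ is negligible outside a set of measure $\lesssim1/R$ per period, Fourier inversion gives
$$\|h\|_\infty\lesssim\min\big(\|h\|_1/R,\ \|h\|_2/\sqrt R\big).\tag{5}$$
Apply this to $h=(\gamma^\flat)^2-\psi_R^2$. Its transform is negligible outside $S+S$, which contains the $6r$-neighbourhood of $2\pi\mathbb Z$. Also $\|h\|_1\lesssim\sqrt\rho R$, by (4) and $\|\gamma^2-\psi_R^2\|_1\ll1$. So $\|h\|_\infty\lesssim\sqrt\rho$, and
$$|\gamma^\flat(\nu)|\ge\tfrac13\qquad(|\nu|\le R).\tag{6}$$

*Step 3: kind (P) is impossible.* Suppose $f$ is of kind (P). Put $h(\nu)=\gamma^\flat(\nu)-\gamma^\flat(\nu-1)$ for $\nu\in2\mathbb Z+\frac12$, and $h(\nu)=0$ otherwise. The same expression formed from $\gamma$ has $2$-norm $O(1)$. Hence $\|h\|_2\lesssim\sqrt{\rho R}$ by (4). Since $\hat h$ is supported in $S\cup(S+\pi)$, (5) gives $|h(\frac12)|\lesssim\sqrt\rho$. But $h(\frac12)=2\gamma^\flat(\frac12)$, contradicting (6).

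From now on $f$ is of kind (L).

*Step 4: periodic patterns.* By (3), (4) and Cauchy–Schwarz,
$$|\gamma^\flat(\nu+q)-\gamma^\flat(\nu)|\ll(\ell^{-2}+qr)(dr)^{1/2}R^{1/2}\ll\ell^{-1}.$$
By (6), $\operatorname{sgn}\gamma^\flat$ therefore agrees on $[-R,R]$ with an odd $q$-periodic sequence $\varepsilon$. By (4), $a=\varepsilon$ at all but $\tilde O(\rho R)$ points of $(0,R)$.

For each positive multiple $m$ of $q$, (2) now shows that there are $\lesssim\rho R$ pairs $\nu,\nu+m$ in $(0,R)$ with $b(\nu)\ne b(\nu+m)$. Summing over $m$ gives $\lesssim\rho R^2/q$ such pairs in all. A residue class modulo $q$ in which the minority sign of $b$ occurs $s$ times contributes $\gg sR/q$ pairs. So the majority signs form a $q$-periodic sequence $\varepsilon'$ with $b=\varepsilon'$ at all but $\tilde O(\rho R)$ points of $(0,R)$.

The sequences $\gamma^\flat\psi_{R/\ell}$ and $\varepsilon\psi_R\psi_{R/\ell}$ differ by $\tilde O(\sqrt{\rho R})$ in $2$-norm. The transform of the first is negligible at distance at least $\pi/(2q)$ from $Z$. The transform of the second consists of Gaussian bumps at the points of $\Gamma$, with negligible overlap. The bump at $\xi$ has squared $L^2$ norm $\asymp|\alpha_\xi|^2R/\ell$. Hence
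$$\sum_{\xi\notin\Xi}|\alpha_\xi|^2\lesssim\rho.$$
By (2) with $0\le m<q$, the normalised periodic autocorrelations of $\varepsilon$ and $\varepsilon'$ differ by $\tilde O(\rho)$. So $|\alpha'_\xi|^2=|\alpha_\xi|^2+\tilde O(\rho)$ for each $\xi$. Summing over $\Xi$ and using Parseval gives $\sum_{\xi\notin\Xi}|\alpha'_\xi|^2\lesssim\rho$ as well.

*Step 5: making $\eta$ small.* For a $q$-periodic sequence, let $\|\cdot\|_A$ be the sum of the moduli of its Fourier coefficients. This is an algebra norm. Put $g(\nu)=\sum_{\xi\in\Xi}\alpha_\xi e^{-i\nu\xi}$. This sequence is real and odd, and $\|g\|_A\le\sqrt d$.

The sequence $g^2-1=g^2-\varepsilon^2$ has at most $d^2+1$ frequencies, and its mean absolute value is $\lesssim\sqrt\rho$. So $\|g^2-1\|_A\lesssim\sqrt\rho$. The binomial series for
$$\operatorname{sgn}g=g\,\big(1+(g^2-1)\big)^{-1/2}$$
then gives $\|\operatorname{sgn}g-g\|_A\lesssim\sqrt\rho$. Also $\operatorname{sgn}g$ differs from $\varepsilon$ on a proportion $\lesssim\rho$ of the residue classes.

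Replace $\varepsilon$ by $\operatorname{sgn}g$, and treat $\varepsilon'$ in the same way. Then $\mathcal E(R)\lesssim\rho R$ and $\eta\lesssim\sqrt\rho$, which suffices. ∎

## 4. The exceptions thin out

Fix $\varepsilon,\varepsilon'$ from Proposition 7. Since $\varepsilon$ is odd, $\alpha_\xi=-i\beta_\xi$ with $\beta_\xi$ real. Redefine $g(\nu)=\sum_{\xi\in\Xi}\alpha_\xi e^{-i\nu\xi}$ for this $\varepsilon$. Then $g$ is real and $\varepsilon g=1+O(\eta)$.

Let $D_T(u)=\sum_{\nu>0}\psi_T(\nu)e^{i\nu u}$. Partial summation, applied once or twice, gives for $0<u\le\pi$
$$|D_T(u)|\ll\min(T,1/u),\quad\operatorname{Im}D_T(u)\ge0,\quad D_T(u)=\frac iu+O\Big(1+\frac1{Tu^2}\Big).\tag{7}$$
The positivity holds because $\psi_T$ is decreasing on $(0,\infty)$. By Poisson summation, if $T\ge\ell$ then $\operatorname{Re}D_T=\pi K_T$ on $[-\pi,\pi]$ up to a negligible error. In particular, $\operatorname{Re}D_T(u)$ is negligible for $\ell/T\le|u|\le\pi$.

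We have $\varepsilon_T(t)=\sum_\xi\alpha_\xi D_T(t-\xi)$. By Cauchy–Schwarz, for $\xi\in\Gamma$ and $|u|\le\pi/q$,
$$\varepsilon_T(\xi+u)=\alpha_\xi D_T(u)+O(q).\tag{8}$$
For $T\le R/\ell$ and $R\le\sqrt N$, up to negligible errors,
$$a_T=\varepsilon_T-2(x\varepsilon)_T,\qquad|(x\varepsilon)_T|\le\mathcal E(R).\tag{9}$$
The same statements hold with $b,\varepsilon',\alpha',y$ in place of $a,\varepsilon,\alpha,x$. Note also that if $0\le u\le\pi/q$ and $\operatorname{dist}(u,\mathcal U)\ge\ell/T$, then Lemma 4 applies at scale $T$ at every point $\xi\pm u$ with $\xi\in\Gamma$.

**Lemma 8.** *Suppose $R\le\sqrt N$ and $\max(\mathcal E(R),q^2)\le X\le R/\Lambda$. Then*
$$|\alpha_\xi|+|\alpha'_\xi|\lesssim X/R\quad(\xi\notin\Xi),\qquad|\alpha_\xi|^2-|\alpha'_\xi|^2\lesssim X/R\quad(\xi\in\Gamma).$$

*Proof.* Let $L=R/\ell$. Choose $u\in[\ell/L,4\ell^2/L]$ with $\operatorname{dist}(u,\mathcal U)\ge\ell/L$. Lemma 4 at $\xi+u$, together with (7)–(9), gives
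$$|\alpha'_\xi|\le|\alpha_\xi|+\tilde O(X/R).$$
If $\xi\notin\Xi$, then Lemma 4 applies at $\xi+u$ and $\xi-u$ with the same sign $\sigma$. Since $\operatorname{Re}a_L(\xi\pm u)=\pm\beta_\xi\operatorname{Im}D_L(u)+O(X)$, we get $|\beta_\xi|\lesssim X/R$. This proves the first claim.

The numbers $|\alpha'_\xi|^2-|\alpha_\xi|^2$ sum to zero. Their positive parts have sum $\lesssim(X/R)\sum|\alpha'_\xi|\le(X/R)(\sqrt d+\eta)$. This proves the second claim. ∎

**Proposition 9.** *Suppose that $R\le\sqrt N$, $\lambda\ge\Lambda$, $\eta\le\lambda^{-4}$ and*
$$\max(\mathcal E(R),q^2)\le X\le\lambda^{-10}R.$$
*Put $\delta=X/\lambda^2$ if $\mathcal U\cap[1/R,\lambda^2/R]=\emptyset$, and $\delta=X/\lambda$ otherwise. Then*
$$\sum_{\nu<R/\lambda}y(\nu)+\sum_{\lambda^3X\le\nu<R/\lambda}x(\nu)\lesssim\delta\tag{10}$$
*and*
$$\mathcal E(R/\lambda)\lesssim\delta+q.\tag{11}$$

*Proof.* Put $h=x-y$ and
$$L=\frac R\ell,\quad L_1=\frac{\ell^2R}\lambda,\quad L_2=\frac R\lambda,\quad L_3=\frac R{\lambda\ell},\quad M=\lambda^2X,\quad M_1=\lambda^3X.$$
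By Lemma 8,
$$\kappa:=\sum_{\xi\notin\Xi}(|\alpha_\xi|^2+|\alpha'_\xi|^2)\lesssim\eta X/R.$$

*Step 1: an expansion.* We claim that, for $T\in\{L,L_1\}$ and $|u|\le\pi/q$,
$$\sum_{\xi\in\Xi}\big(|a_T|^2-|b_T|^2\big)(\xi+u)=-4\operatorname{Re}\big(\overline{D_T(u)}\,h_T(u)\big)+\tilde O\big(X^2+\eta X|D_T(u)|\big).\tag{12}$$
Expand the squares using (9). By orthogonality and $\varepsilon^2=\varepsilon'^2=1$,
$$\sum_{\xi\in\Gamma}|\varepsilon_T(\xi+u)|^2=\sum_{\xi\in\Gamma}|\varepsilon'_T(\xi+u)|^2.$$
The terms here with $\xi\notin\Xi$ total $O(\kappa|D_T|^2+q^3)$, which fits in the error term. The terms quadratic in $x$ or $y$ total $O(dX^2)$. Finally, by (8),
$$\sum_{\xi\in\Xi}\overline{\varepsilon_T(\xi+u)}\,(x\varepsilon)_T(\xi+u)=\overline{D_T(u)}\,(x\varepsilon g)_T(u)+O(dqX),$$
and $\varepsilon g=1+O(\eta)$. The cross term for $b$ is handled identically. This proves (12).

*Step 2: a linear inequality.* Let $k$ be any function with $0\le k(u)\lesssim\min(L_1^2u,1/u)$. We claim that
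$$\int_0^{2/M}k(u)\operatorname{Im}h_L(u)\,du\lesssim\delta.\tag{13}$$
Suppose $\ell/L\le u\le2/M$ and $\operatorname{dist}(u,\mathcal U)\ge\ell/L$. By Lemma 4, the left side of (12) with $T=L$ is non-negative. Also $\operatorname{Re}D_L(u)$ is negligible and $\operatorname{Im}D_L(u)\asymp1/u$. Hence
$$\operatorname{Im}h_L(u)\lesssim X^2u+\eta X\ll X/\lambda^2.$$
These $u$ contribute $\lesssim\delta$ to (13).

The remaining $u$ form a set of measure $\lesssim1/R$, on which we use $|h_L|\ll X$. Since $k\lesssim L_1$, they contribute $\lesssim X/\lambda$. If $\mathcal U$ misses $[1/R,\lambda^2/R]$, then each remaining $u$ satisfies $u\lesssim1/R$ or $u\ge\lambda^2/(2R)$. In both cases $k(u)\lesssim R/\lambda^2$, so the contribution is $\lesssim X/\lambda^2$. This proves (13).

*Step 3: the exceptions of $b$.* Write $[w]=\sum_{\nu>0}w(\nu)\psi_{L_1}(\nu)^2$. Let $\Omega\subset\mathbb R/2\pi\mathbb Z$ be the set of points at distance more than $1/M$ from $\Xi$.

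On $\Omega$ we have $|b_{L_1}|\lesssim M$, by (7)–(9) and Lemma 8. Lemma 4 applies outside a set of measure $\lesssim1/L_1$, and $M^2/L_1\le\delta$. Hence
$$\int_\Omega(\operatorname{Im}a_{L_1})^2\frac{dt}{2\pi}\le\int_\Omega\big(|a_{L_1}|^2-|b_{L_1}|^2\big)\frac{dt}{2\pi}+\tilde O(\delta).\tag{14}$$

Consider the left side first. We have $\operatorname{Im}\varepsilon_{L_1}(t)=-\sum_\xi\beta_\xi\operatorname{Re}D_{L_1}(t-\xi)$. Its squared norm in $L^2(\Omega)$ is $O(\kappa L_1)\lesssim X/\lambda^4$. By Parseval,
$$\int_\Omega\big(2\operatorname{Im}(x\varepsilon)_{L_1}\big)^2\frac{dt}{2\pi}=2[x]+O(dX^2/M).$$
So, by (9) and Cauchy–Schwarz, the left side of (14) is $2[x]+\tilde O(\delta)$.

The integrand on the right of (14) has integral zero over the whole circle, since $|a|=|b|$. By (12), its integral over $\Omega$ is therefore
$$4\int_{-1/M}^{1/M}\big(\operatorname{Re}D_{L_1}\operatorname{Re}h_{L_1}+\operatorname{Im}D_{L_1}\operatorname{Im}h_{L_1}\big)\frac{du}{2\pi}+\tilde O(\delta).$$
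For the first product, the range can be extended to $[-\pi,\pi]$ with negligible error. It contributes $2[x]-2[y]$.

For the second product, write $h_{L_1}=K_T*h_L$, where $T^{-2}=L_1^{-2}-L^{-2}$, so that $T\asymp L_1$. The contribution is $\frac4\pi\int_0^\infty k\operatorname{Im}h_L$, where
$$k(v)=\int_0^{1/M}\big(K_T(v-u)-K_T(v+u)\big)\operatorname{Im}D_{L_1}(u)\,du.$$
This kernel is non-negative for $v\ge0$ by (7), and its integral beyond $2/M$ is negligible. We have $k(0)=0$ and $|k'|\ll L_1^2$. Splitting the integral at $u=v/2$ gives $k(v)\ll\ell/v$. So (13) bounds the contribution above by $\tilde O(\delta)$.

Thus (14) reads $2[x]\le2[x]-2[y]+\tilde O(\delta)$. Therefore
$$\sum_{\nu<L_1}y(\nu)\lesssim\delta.\tag{15}$$

*Step 4: the distant exceptions of $a$.* For $\nu>0$,
$$\omega(\nu):=e^{-\nu/L_2}-e^{-\nu/M_1}=\frac2\pi\int_0^\infty k(u)\sin\nu u\,du,\qquad k(u)=\frac u{u^2+L_2^{-2}}-\frac u{u^2+M_1^{-2}}.$$
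This $k$ is admissible in (13), and $\int_{2/M}^\infty k\le(M/M_1)^2=\lambda^{-2}$. So $\sum_\nu h(\nu)\psi_L(\nu)\omega(\nu)\lesssim\delta$. By (15), the part of this sum involving $y$ is $\tilde O(\delta)$. Since $\omega\ge0$, and $\psi_L\omega\gg1$ on $[M_1,L_2]$, we obtain (10).

*Step 5: the remaining exceptions of $a$.* Put $X'=\sum_{\nu<M_1}x(\nu)$, $u_0=1/(10M_1)$, $\tau=\ell^{-3}$, and
$$G(t)=-2\sum_{\nu<M_1}x(\nu)\varepsilon(\nu)\psi_{L_3}(\nu)\cos\nu t.$$
Note that $M_1^2/L_3\lesssim\delta$. By (7)–(10), for $\xi\in\Xi$ and $u_0\le u\le\pi/q$,
$$\operatorname{Re}a_{L_3}(\xi+u)=\frac{\beta_\xi}u+G(\xi+u)+\tilde O(\delta+q),\qquad|b_{L_3}(\xi+u)|=\frac{|\alpha'_\xi|}u+\tilde O(\delta+q).$$

Suppose $|\beta_\xi|\ge\tau$. Then $|\alpha'_\xi|\ge|\beta_\xi|-\tilde O(X/R)$ by Lemma 8, and $XM_1/R\le\delta$. So Lemma 4 gives
$$\Big|\frac{\beta_\xi}u+G(\xi+u)\Big|\ge\frac{|\beta_\xi|}u-\delta_1,\qquad\text{where }q\le\delta_1\lesssim\delta+q,\tag{16}$$
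for all $u\in[u_0,\pi/q]$ outside a set of measure $\lesssim1/L_3$. Both sides of (16) have Lipschitz constant $O(M_1^2)$. After enlarging $\delta_1$ by $\tilde O(\delta)$, (16) therefore holds on all of $[u_0,\pi/q]$.

Put $u_1=\tau/(2\delta_1)$, which lies in $(u_0,\pi/q)$. By (16), the function $\beta_\xi/u+G(\xi+u)$ does not vanish on $[u_0,u_1]$. At $u_0$ it has the sign of $\beta_\xi$, because $\tau/u_0>2X$. It therefore keeps this sign, and (16) gives $\beta_\xi G(\xi+u)\ge-\delta_1$ on $[u_0,u_1]$.

If instead $|\beta_\xi|<\tau$, then trivially $\beta_\xi G(\xi+u)\ge-2\tau X'$. Now sum over $\Xi$, using $\sum_{\xi\in\Xi}\beta_\xi\cos\nu(\xi+u)=g(\nu)\sin\nu u$. This gives
$$\sum_{\nu<M_1}x(\nu)\,(\varepsilon g\psi_{L_3})(\nu)\sin\nu u\le d\delta_1+d\tau X'\qquad(u_0\le u\le u_1).$$

Integrate this against $du/u$ over $[u_0,u_1]$, noting that $\log(u_1/u_0)\le\ell$. Here $\varepsilon g\psi_{L_3}=1+o(1)$ uniformly for $0<\nu<M_1$. The sine integral $\operatorname{Si}(s)=\int_0^s\frac{\sin v}v\,dv$ satisfies $0\le\operatorname{Si}(s)\le s$ for $s\ge0$, and $\operatorname{Si}(s)\ge0.9$ for $s\ge1$. Since $\nu u_0\le0.1$, we obtain
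$$(0.8-o(1))X'-O(1/u_1)\le\ell d\delta_1+X'/\ell.$$
Hence $X'\lesssim\delta+q$. Together with (10), this proves (11). ∎

## 5. Proof of Theorem 3

**Iteration.** Put $X_*=\Lambda q^2\le N^{1/1000}$. Let $r_k\ge9k/10$ be the number of regular indices among $i_0,\dots,i_0+k-1$, and set
$$X_k=\max\big(X_*,\ \Lambda^{-10-5r_k/3}R_{i_0}\big).$$
We claim that $\mathcal E(R_{i_0+k})\le X_k$ as long as $R_{i_0+k}\ge N^{1/10}$.

The case $k=0$ is Proposition 7. At an irregular index, the inductive step follows from the monotonicity of $\mathcal E$. At a regular index, it follows from (11) with $\lambda=\Lambda$ and $X=X_k$. The hypothesis $X_k\le\Lambda^{-10}R_{i_0+k}$ holds because $5r_k/3\ge3k/2$.

For the last admissible $k$ we have $\Lambda^{-3k/2}R_{i_0}\le1$, since $R_{i_0}\ge N^{1/3}$. Hence
$$\mathcal E(N^{1/10})\le X_*.$$

Lemma 8 now gives $\eta\lesssim qX_*N^{-1/10}$. So we may apply Proposition 9 once more, with $R=N^{1/10}$, $X=X_*$ and $\lambda=X_*^2$. The left side of (10) is then an integer of size $\lesssim1/X_*$, so it is zero. Thus
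$$y=0\ \text{ on }(0,N^{0.09}),\qquad x=0\ \text{ on }[X_*^7,N^{0.09}).$$

**Removing the last exceptions.** Choose a multiple $m$ of $q$ in $[2X_*^7,3X_*^7]$. Define the even sequence $a^\sharp$ by $a^\sharp(\nu)=a(\nu)$ for $|\nu|<X_*^7$, and $a^\sharp(\nu)=\operatorname{sgn}(\nu)\varepsilon(\nu)$ otherwise. Put
$$A(t)=\tfrac12\sum_\nu\big(a^\sharp(\nu)-a^\sharp(\nu-m)\big)e^{i\nu t},\qquad E(t)=\sum_{0<\nu<m}\varepsilon'(\nu)e^{i\nu t}.$$
Each residue class modulo $m$ has at most one point in $(-X_*^7,X_*^7)$. So $a^\sharp$ changes value exactly once along each class, and $A$ has exactly $m$ non-zero coefficients, all $\pm1$. Therefore $V=|A|^2-|E|^2$ has integer Fourier coefficients and mean zero.

Let $T=N^{0.08}$. Then $(1-e^{imt})\operatorname{Re}a_T$ and $(1-e^{imt})b_T$ differ from $A$ and $E$ respectively by $O(m/\sqrt T)$ in $L^2$. Lemma 4 applies outside a set of measure $\lesssim1/T$, so
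$$\int_0^{2\pi}\max(-V,0)\lesssim m^{3/2}T^{-1/2}+m^2T^{-1}\ll N^{-0.02}.$$
Hence $\|V\|_1=o(1)$, and $V=0$ by integrality.

It follows that the extreme frequencies of $A$ differ by $m-1$. The spectrum of $A$ is symmetric about $m/2$, so it lies in $(0,m)$. Thus $a^\sharp(\nu)=a^\sharp(\nu+m)=\varepsilon(\nu)$ for all $\nu>0$. We conclude that *both $a$ and $b$ are $q$-periodic on $(0,N^{0.09})$.*

**Conclusion.** By (2), $\Delta_{jk}=0$ for $j,k\in\{0,q,\dots,dq\}$. By Lemma 5, there is a non-zero $v$ in the span of $1,z^q,\dots,z^{dq}$ with $\Delta_-v=0$. Then $\langle\Delta_+v,v\rangle=\langle\Delta v,v\rangle=0$, so $\Delta v=0$. In other words,
$$Qv_1=Q^*v_2,\qquad v_1=T_Q^*v,\quad v_2=T_{Q^*}^*v.$$
Since $Q(0)Q^*(0)\ne0$, both $v_1$ and $v_2$ are non-zero polynomials of degree at most $dq$.

By Lemma 5, $Q^*$ has at most $d$ zeros outside the closed disc. So $Q$ has at most $d+dq$ zeros outside it, and at most $d$ in the open disc. Therefore at least $N/2$ zeros of $Q$, counted with multiplicity, lie on the unit circle.

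The Erdős–Turán theorem [ET] says that the number of zeros of a Littlewood polynomial of degree $n$ with argument in an arc $I$ is $n|I|/2\pi+O(\sqrt{n\log n})$. So each zero of $Q$ has multiplicity $O(\sqrt{N\ell})$, and $Q$ has $\gg\sqrt{N/\ell}$ distinct unimodular zeros. Each of them gives a zero of $f=2\operatorname{Re}(e^{it/2}Q(e^{it}))$. This proves Theorem 3, and hence Theorem 1. ∎

## 6. Proof of Theorem 2

This section has its own notation. We use the theorem of Konyagin [K] and McGehee–Pigno–Smith [MPS]: a trigonometric polynomial with $k$ non-zero coefficients, all integers, has $L^1$ norm $\gg\log k$. The idea of applying it after multiplying by a factor $|1-e^{iqt}|^2$ comes from [E1, S, B2].

Write $f(t)=2\sum_{n\in A}\cos nt=\sum_{n\in\mathbb Z}a_ne^{int}$. Then $a_n\in\{0,1\}$ for $n\ne0$, and $a_0\in\{0,2\}$. Let $s$ be the step function equal to $\operatorname{sgn}f$ almost everywhere. Let $Z$ be its set of jumps, and $d$ their number per period. Put $D=d+1$ and $\ell=\log N$. We may assume $D\le\ell^{2/7}$.

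By Dirichlet's theorem, there is $q\le(\ell+1)^d$ with $|e^{iqt}-1|\ll1/\ell$ on $Z$.

**Step 1: few breaks of periodicity.** Put $T(t)=|1-e^{iqt}|^2$. For $Y\ge1$,
$$\sum_{Y\le|n|\le2Y}|\hat s(n)|^2\ll\|s(\cdot+1/Y)-s\|_2^2\ll D/Y.$$
Hence $\sum_{|n|\le Y}|\hat s(n)|\ll\sqrt D\log 2Y$. Integrating by parts twice gives
$$|\widehat{sT}(n)|\ll\frac D{\ell^2|n|}+\frac{Dq^2}{n^2}.$$
Use the first estimate for $|n|\le Dq^2$ and the second for larger $|n|$. Since $\sum_{n\ne0}a_n/|n|\ll\ell$, we get
$$\|fT\|_1=\int_0^{2\pi}fsT\ll\sum_na_n|\widehat{sT}(n)|\ll D^{3/2}\log\ell.$$

The coefficients of $fT$ are the integers $2a_n-a_{n-q}-a_{n+q}$. For $n\notin\{0,\pm q\}$, such a coefficient is non-zero whenever $a_n\ne a_{n+q}$. By the $L^1$ theorem, there is therefore an integer $K\ge\ell q$ with
$$\#\{n:a_n\ne a_{n+q}\}\le K,\qquad\log K\ll D^{3/2}\log\ell.\tag{17}$$
In particular $K=N^{o(1)}$.

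**Step 2: each range of scales carries mass.** Let $\Gamma=\{2\pi j/q:0\le j<q\}$ and $\Xi=\{\xi\in\Gamma:\operatorname{dist}(\xi,Z)<\pi/q\}$, so that $|\Xi|\le d$. Fix a smooth even function $\chi$ with $0\le\chi\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put $\check\chi(v)=\frac1{2\pi}\int\chi(u)e^{iuv}du$. For $\xi\in\Gamma$, define
$$J_\xi(x,L)=\frac1{2\pi}\int f(\xi+u)\chi(Lu)e^{-ixu}du=\frac1L\sum_na_ne^{in\xi}\check\chi\Big(\frac{n-x}L\Big).$$
Let $L_i=K^{20i}$, and let $I\gg\ell/\log K$ be the largest index with $L_I\le\sqrt N$. Set
$$w_{\xi,i}=\frac1{2\pi}\int|f(\xi+u)|\big(\chi(L_iu)-\chi(L_{i+1}u)\big)du\ge0.$$
We claim that, for $1\le i\le I$,
$$Dw_{0,i}+\sum_{\xi\notin\Xi}w_{\xi,i}\gg1.\tag{18}$$

Call $x\in\mathbb Z$ *flat* if $a_n=a_{n+q}$ whenever $|n-x|\le KL_i$. On that window, $a$ then agrees with a $q$-periodic sequence, the *pattern* at $x$. At most $3K^2L_i<N$ integers are not flat, so some element of $A$ is flat. Let $x$ be the largest flat integer whose pattern $p$ is non-zero, and let $x'$ be the next flat integer. The pattern at $x'$ is zero, and $x'-x\le4K^2L_i$.

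Write $\hat p(\xi)=q^{-1}\sum_{n\bmod q}p_ne^{in\xi}$. Poisson summation and the rapid decay of $\check\chi$ give
$$J_\xi(x,L_i)-J_\xi(x',L_i)=\hat p(\xi)+O(K^{-10}).$$
The same difference at scale $L_{i+1}$ is $O((x'-x)/L_{i+1})=O(K^{-10})$. Subtracting, we find
$$|\hat p(\xi)|\le2w_{\xi,i}+O(K^{-10}).$$
Since $p\ge0$, we have $|\hat p(\xi)|\le\hat p(0)$. Therefore
$$1\le\max p\le D\hat p(0)+\sum_{\xi\notin\Xi}|\hat p(\xi)|,$$
and (18) follows.

**Step 3: the total mass is small.** If $\xi\notin\Xi$, then $s$ is constant within distance $\pi/q$ of $\xi$. So the sum over $i$ telescopes:
$$\sum_{i=1}^I\sum_{\xi\notin\Xi}w_{\xi,i}=\sum_{\xi\notin\Xi}s(\xi)\big(J_\xi(0,L_1)-J_\xi(0,L_{I+1})\big)\ll\frac1q\sum_{n\bmod q}\Big|\sum_{\xi\notin\Xi}s(\xi)e^{in\xi}\Big|.$$
The inner sum splits into $O(D)$ geometric series. So the right side is $\ll D\log2q\ll D^2\log\ell$.

Now discard the $O(D)$ indices $i$ for which $Z$ meets $[1/L_{i+1},2/L_i]$. The remaining indices form $O(D)$ runs of consecutive integers. Since $f$ is even, it has one sign on the supports of all the cut-offs $\chi(L_iu)-\chi(L_{i+1}u)$ in a run. So the sum of $w_{0,i}$ over a run telescopes to $O(1)$.

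Summing (18) over the remaining indices gives $I\ll D^2\log\ell$. With (17), this yields
$$\ell\ll D^{7/2}(\log\ell)^2,$$
which is Theorem 2. ∎
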